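\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cI{\mathcal{I}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cT{\mathcal{T}}
\newcommand\cX{\mathcal{X}}
\newcommand\bA{\mathbf{A}}
\newcommand\bC{\mathbf{C}}
\newcommand\bM{\mathbf{M}}
\newcommand\bP{\mathbf{P}}
\newcommand\bQ{\mathbf{Q}}
\newcommand\bR{\mathbf{R}}
\newcommand\bS{\mathbf{S}}
\newcommand\bY{\mathbf{Y}}
\newcommand\bZ{\mathbf{Z}}
\newcommand\fR{\mathfrak{R}}
\newcommand\fS{\mathfrak{S}}
\newcommand\fX{\mathfrak{X}}
\renewcommand\b{\beta}
\newcommand\Mbar{\overline{M}}
\newcommand\ch{\mathrm{ch}}
\newcommand\ext{\mathrm{Ext}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\spec{\mathrm{Spec}\,}
\newcommand\spf{\mathrm{Spf}\,}
\newcommand\vir{\mathrm{vir}}
\newcommand\GW{\mathsf{GW}}
\newcommand\GV{\mathsf{GV}}
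\newcommand\pf{\noindent{\em Proof.\/} }
\newcommand\qed{\hfill QED\medskip}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{defn}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\begin{document}
\begin{center}
Genus zero Gopakumar-Vafa classes in every dimension
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip\noindent
{\bf Abstract.} Let $X$ be a smooth quasi-projective variety of dimension at
least 3. The stable sheaves on $X$ which come from smoothable curves of genus
zero form a closed subscheme of Simpson's moduli space, with an integral virtual
class. If $X$ is semipositive, for instance any threefold or any variety with
$-K_X$ nef, these classes satisfy the genus zero Gopakumar-Vafa formula modulo
rational equivalence on the Chow variety. For Calabi-Yau threefolds they agree
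there with the Donaldson-Thomas classes, so Katz's conjecture holds as an
identity of algebraic cycles.

\section{Introduction.}
Let $X$ be a projective Calabi-Yau threefold, and let $S(X,\b)$ be the moduli
space of stable sheaves of dimension 1 on $X$ with class $\b\in H_2(X,\bZ)$ and
Euler characteristic 1. Katz \cite{katz} conjectured that the integers
$n_\b=\deg[S(X,\b)]^\vir$ determine the genus 0 Gromov-Witten invariants by
\begin{equation}\label{numerical}
N_\b=\sum_{k\mid\b}\frac{n_{\b/k}}{k^3}.
\end{equation}
He proved this for the local contribution of a contractible $\bP^1$. The main
step was to show that each stable sheaf on such a curve is the structure sheaf
of a thickening with $h^0=1$ and $h^1=0$.

When $H^1(\cO_X)=0$, the equality of numbers (\ref{numerical}) now follows from
Pardon's proof of the MNOP conjecture \cite{pardon} and Toda's wall-crossing
formula \cite[Theorem~6.4]{toda}; see also \cite[Appendix~C]{koseki}. There is a
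conjectural analogue for Calabi-Yau fourfolds \cite{cmt}. It has been proved for
local $\bP^2$ \cite{caop2}, and its counterpart for stable pairs is proved in
\cite{kt}. On other varieties the deformation theory of sheaves does not give a
class of the dimension required by Gromov-Witten theory. Such a class was
anticipated for Fano threefolds in \cite[Section~2]{katz}, but the
Donaldson-Thomas class there always has dimension 1 \cite{cao}. Numerical
integrality in genus 0 is known for semipositive manifolds by symplectic methods
\cite{ip}. For threefolds, unramified maps give another approach in the Fano and
primitive Calabi-Yau cases \cite{nesterov}.

In this paper we turn the conclusion of Katz's main step into a definition. For
any smooth quasi-projective $X$ of dimension $n\ge3$, let
$R(X,\b)\subset S(X,\b)$ consist of the stable sheaves $f_*\cO_\Sigma$, where
$f:\Sigma\to X$ is finite and $\Sigma$ is a possibly nonreduced degeneration of
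$\bP^1$ with $h^0(\cO_\Sigma)=1$. We show that this is a closed subscheme, with
an integral virtual class of dimension
\[
v(\b)=n-3+c_1(X)\cdot\b .
\]
Let $\GV_\b$ and $\GW_\b$ be the images of $[R(X,\b)]^\vir$ and
$[\Mbar_{0,0}(X,\b)]^\vir$ in the Chow group of the Chow variety, and let $[k]$
denote multiplication of cycles by $k$. For semipositive $X$ we prove
\begin{equation}\label{main}
\GW_\b=\sum_{k\mid\b}\frac{[k]_*\GV_{\b/k}}{k^3}\ \ \mbox{if } c_1(X)\cdot\b=0,
\qquad
\GW_\b=\GV_\b\ \ \mbox{otherwise}.
\end{equation}
This covers all threefolds, and Calabi-Yau and Fano varieties of every dimension
$n\ge 3$. For Calabi-Yau threefolds we also prove that $\GV_\b$ is the image of
$[S(X,\b)]^\vir$. Thus (\ref{numerical}) and all of its local versions are the
degrees of a single rational equivalence.

Section~\ref{sec:def} constructs the classes (Proposition~\ref{space}) and
states the results (Theorems~\ref{covers} and \ref{dt}). Its main tool is
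Langton's elementary modification \cite{langton}, performed along blowups of the
space of stable maps. Chung and Kiem did this for cubics \cite{ck}, and a
different moduli space of finite maps from nonreduced curves was studied by
H\o nsen \cite{honsen}. Section~\ref{sec:covers} proves (\ref{main}) by
following the virtual class through these modifications. Section~\ref{sec:cy}
makes the comparison with Donaldson-Thomas theory. Its strategy is Pardon's
generic transversality \cite{pardon}, which builds on \cite{ip}; a version
preserving the volume form appears in \cite{kt}. We replace their analytic
deformations by a formal one and algebraize, in order to keep track of rational
equivalence. An appendix shows that (\ref{main}) can fail without
semipositivity.

\medskip
We work over $\bC$. A Calabi-Yau threefold is a smooth quasi-projective
threefold with an algebraic volume form. A sum over $k\mid\b$ runs over all
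pairs $(k,\b')$ with $k\b'=\b$. Sheaves have proper support of dimension at most
1, and are called {\em acyclic\/} if $H^0=H^1=0$.

\section{Definition of the Invariants.}\label{sec:def}

Let $X$ be a smooth locally closed subvariety of $\bP=\bP^N$ of dimension
$n\ge3$, and let $\b$ have degree $d>0$. A sheaf of dimension 1 with $\chi=1$ is
stable exactly when all of its proper subsheaves have $\chi\le0$. We write
$Z_\b$ for the Chow variety of {\em connected\/} 1-cycles of class $\b$ in $X$,
and $c$ for the proper map taking a stable sheaf or a stable map to its cycle.

A {\em genus zero curve\/} is a projective scheme $\Sigma$ of dimension 1 with
$h^0(\cO_\Sigma)=1$ and $h^1(\cO_\Sigma)=0$. A finite map $f:\Sigma\to\bP$ is
equivalent to the sheaf of algebras $\cA=f_*\cO_\Sigma$, which we call a
{\em genus zero algebra\/}. Families are always flat. A family of genus 0 stable
maps has $R^1f_*\cO=0$, so it also defines a family $f_*\cO$ of genus zero
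algebras.

\begin{lem}\label{core}
A genus zero algebra $\cA$ has a smallest subsheaf $\cB$ with $\chi(\cB)=1$. It
is stable, and $\cA/\cB$ is acyclic.
\end{lem}

\pf Every $G\subset\cA$ has $\chi(G)\le h^0(G)\le1$. If $\chi(G)=1$, then
$h^0(G)=1$ and $h^1(G)=0$, so $\cA/G$ is acyclic. If $\chi(G)=\chi(G')=1$, then
$\chi(G\cap G')=2-\chi(G+G')\ge1$. So the subsheaves with $\chi=1$ are closed
under intersection. A strict inclusion between two of them lowers the degree.
Hence there is a smallest one, and its proper subsheaves have $\chi\le0$. \qed

We call $\cB$ the {\em core\/} of $\cA$. It equals $\cA$ if and only if $\cA$ is
stable.

\begin{lem}\label{algebra}
Let $\cB$ be a family of stable sheaves on $\bP$ with $h^0=1$ and $h^1=0$, over
a scheme $T$ of finite type.
\begin{description}
\item{i.} If $\cB$ is a subsheaf with flat quotient of a family $\cA$ of genus
zero algebras, then it is a subalgebra.
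\item{ii.} There is at most one algebra structure on $\cB$ with a given unit.
\end{description}
\end{lem}

\pf We may take $T$ local and Artinian. We claim that for any coherent $G$
\begin{equation}\label{nomaps}
H^0(G)=0\quad\Longrightarrow\quad\Hom(\cB,G)=0 .
\end{equation}
Since $\cB$ is an iterated extension of copies of its closed fiber, it is enough
to consider a map from that fiber. Its image has $H^0=0$ as a subsheaf of $G$,
and $H^1=0$ as a quotient of the fiber. So its kernel has $\chi=1$, and the map
vanishes by stability.

In (i) the quotient $Q=\cA/\cB$ is acyclic, so $1\in\cB$. Applying
(\ref{nomaps}) to $Q$ and then to $\mathcal{H}om(\cB,Q)$ gives
$\Hom(\cB\otimes\cB,Q)=0$. Thus $\cB$ is closed under multiplication.

In (ii) let $\lambda,\lambda':\cB\hookrightarrow\mathcal{E}nd(\cB)$ be two
multiplications. Both sheaves have $H^0=\cO(T)$, and $H^1(\cB)=0$, so the
cokernel of $\lambda'$ has no sections. By (\ref{nomaps}), $\lambda$ factors
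through $\lambda'$. Evaluating at the unit gives $\lambda=\lambda'$. \qed

\begin{lem}\label{modify}
Let $\cA$ be a family of genus zero algebras over an integral variety $V$, and
let $e$ be the least degree of the core of a fiber. Let $Y$ be the relative Quot
scheme of quotients of $\cA$ whose kernel has degree $e$ and $\chi=1$, with
universal sequence
\[
0\to\cB\to\cA|_Y\to Q\to0 .
\]
\begin{description}
\item{i.} $Y$ is a closed subscheme of $V$, and $\cB$ is a subalgebra whose
fibers are the cores.
\item{ii.} If $Y$ is a Cartier divisor, then $\cA'=\ker(\cA\to Q)$ is a family
of genus zero algebras, all of whose cores have degree greater than $e$.
\end{description}
\end{lem}

\pf A subsheaf of a fiber with degree $e$ and $\chi=1$ contains the core, so it
equals the core by the choice of $e$. Hence the proper map $Y\to V$ is
injective. It is unramified because $\Hom(\cB_y,Q_y)=0$ by (\ref{nomaps}).
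Together with Lemma~\ref{algebra} this proves (i).

In (ii), $\cA'$ is a subalgebra by (i), and it is flat because $Q$ has
Tor-dimension at most 1 over $V$. Off $Y$ it equals $\cA$. At $y\in Y$ we have
\begin{equation}\label{flip}
0\to Q_y\to\cA'_y\to\cB_y\to0,
\end{equation}
so $\cA'_y$ has genus zero. The image of its core in $\cB_y$ contains 1 and has
$H^1=0$, so it is all of $\cB_y$. If that core has degree at most $e$, it
therefore splits (\ref{flip}).

Suppose so, and pull back to an arc $\spec\bC[[t]]\to V$ through $y$ on which
$Y$ has equation $t^m$. The splitting gives a surjection $\cA'\to Q_y$ which
extends $t^m\cA\simeq\cA\to Q_y$. Let $\cA''$ be its kernel and put
$G=\cA/\cA''$. Then $t^{m+1}G=0$ and $G/t^mG=Q$, and multiplication by $t^m$ is
an isomorphism $G/tG\to t^mG$. So $G$ is a quotient of $\cA$ which is flat over
$\bC[t]/t^{m+1}$. This contradicts the fact that the Quot scheme has equation
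$t^m$. \qed

Whenever $Y\ne V$, we can blow up $Y$ and replace $\cA$ by $\cA'$. We call this
replacement a {\em modification\/}. It does not change the generic fiber, and
after at most $\deg\cA$ steps we have $Y=V$. If the generic fiber is stable,
every fiber is then stable.

Genus zero curves form an open substack $\mathfrak G$ of the algebraic stack of
all curves \cite{stacks}. Let $\fR\subset\mathfrak G$ be the reduced closure of
the open point $[\bP^1]$. It is irreducible of dimension $-3$. Let $R(X,\b)$ be
the stack of finite maps $f:\Sigma\to X$ of class $\b$ such that $\Sigma$
belongs to $\fR$ and $f_*\cO_\Sigma$ is stable.

\begin{prop}\label{space}
The map $f\mapsto f_*\cO_\Sigma$ is a closed immersion $R(X,\b)\to S(X,\b)$. The
complex $(R\pi_*f^*T_X)^\vee$, where $\pi$ is the universal curve, is a perfect
obstruction theory relative to $\fR$. It defines a class
\[
[R(X,\b)]^\vir\in A_{v(\b)}(R(X,\b))
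\]
with integer coefficients.
\end{prop}

\pf By Lemma~\ref{algebra} and the simplicity of stable sheaves, the map is a
monomorphism. This remains true if we allow all curves in $\mathfrak G$. In
particular $R(\bP,d)$ is a separated algebraic space. It is smooth over $\fR$,
since a globally generated bundle on a genus zero curve has no $H^1$. So it is
integral, and birational to $\Mbar_{0,0}(\bP,d)$.

Choose a projective variety $V$ with a generically finite surjection to
$\Mbar_{0,0}(\bP,d)$. Blowing up and modifying $f_*\cO$ gives a dominant map
from a projective variety to $R(\bP,d)$. Hence $R(\bP,d)$ is proper, and its
monomorphism to $S(\bP,d)$ is a closed immersion. An $\cO_\bP$-algebra is an
$\cO_X$-algebra exactly when it is an $\cO_X$-module, so $R(X,\b)$ is the
preimage of $R(\bP,d)$ in $S(X,\b)$.

Finally, $R(X,\b)$ is open in the space of maps to $X$ from the universal curve
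over $\fR$. Its usual relative obstruction theory has rank $n+c_1(X)\cdot\b$,
and the class is the virtual pullback of $[\fR]$ \cite{bf,manolache}. \qed

The construction works in smooth families of varieties, so by \cite{bf} the
class is deformation invariant.

\begin{defn}
The {\em Gopakumar-Vafa class\/} is
$\GV_\b=c_*[R(X,\b)]^\vir\in A_{v(\b)}(Z_\b)$. We also put
$\GW_\b=c_*[\Mbar_{0,0}(X,\b)]^\vir$.
\end{defn}

We say that $X$ is {\em semipositive\/} if no class $\b'$ of a genus 0 stable
map satisfies $3-n\le c_1(X)\cdot\b'<0$. This is automatic if $n=3$ or if $-K_X$
is nef.

\begin{thm}\label{covers}
If $X$ is semipositive, then (\ref{main}) holds in $A_{v(\b)}(Z_\b)_\bQ$.
\end{thm}

\begin{thm}\label{dt}
If $X$ is a Calabi-Yau threefold and $[S(X,\b)]^\vir$ is the Donaldson-Thomas
class of \cite{thomas,katz}, then $c_*[S(X,\b)]^\vir=\GV_\b$ in $A_0(Z_\b)$.
\end{thm}

\begin{cor}\label{katzchow}
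For every Calabi-Yau threefold,
\[
c_*[\Mbar_{0,0}(X,\b)]^\vir=\sum_{k\mid\b}\frac1{k^3}\,[k]_*c_*[S(X,\b/k)]^\vir
\quad\mbox{in }A_0(Z_\b)_\bQ .
\]
\end{cor}

Taking degrees gives (\ref{numerical}) separately on each compact connected
component of $Z_\b$. The multiples of a contractible curve are isolated points
of the Chow variety, and there we recover \cite[Corollary~3.4]{katz}.

\medskip\noindent
{\bf Remark.} The variety $R(\bP^4,d)$ is the closure in $S(\bP^4,d)$ of the
structure sheaves of smooth rational curves. By Theorem~\ref{covers}, the genus
0 Gopakumar-Vafa invariants of the quintic threefold are Chern numbers of vector
bundles on these varieties:
\[
n_d=\int_{R(\bP^4,d)}c_{5d+1}(\pi_*f^*\cO(5))\qquad\mbox{for all }d\ge 1.
\]
For $d=1,2$ these are the classical counts of lines and conics.

\section{Multiple covers.}\label{sec:covers}

We prove Theorem~\ref{covers} by first finding the shape of $\GW_\b-\GV_\b$, and
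then reading off its coefficients from a local $\bP^1$. Chow groups have
rational coefficients in this section.

Fix $d$. For each $e\mid d$ let $X_e$ be the total space of
$\cO(-1)^2\oplus\cO^{n-3}$ over $\bP^1$, embedded so that the zero section has
degree $e$. After increasing $N$, both $X$ and all the $X_e$ lie in $\bP$. We
treat this finite list of semipositive varieties at once, and write $X$ for any
member. All linear relations below have the {\em same coefficients for every
member of the list\/}.

\subsection{The effect of a modification.}

Let $\cN$ be the normal bundle of $X$ in $\bP$. It is globally generated. Given
a family $\cA$ of genus zero algebras over $V$, let $V_X\subset V$ be the
locally closed subscheme over which $\cA$ is an $\cO_X$-algebra with proper
support in $X$. Then $E_\cA=\pi_*(\cA\otimes\cN)$ is a vector bundle on $V_X$.
The map $I_X\to\cA$ induces a surjection from $E_\cA^\vee$ to the conormal sheaf
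of $V_X$, so the normal cone embeds in $E_\cA$. Intersection with the zero
section defines a bivariant class
\[
\iota^!_\cA:A_*(V)\to A_*(V_X).
\]
By functoriality of virtual pullbacks \cite{manolache}, it takes the fundamental
classes of $R(\bP,d)$ and $\Mbar_{0,0}(\bP,d)$ to the corresponding virtual
classes for $X$. The same holds for the space $\Mbar_\tau(\bP)$ of stable maps
glued according to a tree $\tau$.

A {\em datum $\cD$ of degree $e$\/} consists of:
\begin{itemize}
\item an integral projective variety $V$, with a family $\cA$ of genus zero
algebras of degree $e$;
\item a map $z$ from $V$ to the Chow variety of degree $d$ cycles in $\bP$, such
that $z_x\ge[\cA_x]$ and the two cycles have the same support, for all $x\in V$;
\item maps $p_1,\dots,p_m:V\to\bP$ with $p_i(x)$ in the support of $z_x$, and
integers $l_1,\dots,l_m\ge0$.
\end{itemize}
It does not involve $X$. Its class is
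\[
\langle\cD\rangle=z_*\Big(\prod_ip_i^*\ch_{l_i}(\cN)\cap\iota^!_\cA[V]\Big)
\in\bigoplus_{\deg\b=d}A_*(Z_\b).
\]
Replacing $V$ by an alteration multiplies this class by the degree of the
alteration. For data of degree $e$, we write $\equiv$ for equality of classes
modulo a linear combination of classes of data of smaller degree.

\begin{lem}\label{lower}
\
\begin{description}
\item{i.} If $\cA$ contains a family $\cB$ of genus zero subalgebras with flat
quotient $Q\ne0$, then $\langle\cD\rangle\equiv0$.
\item{ii.} If $\cD'$ is obtained from $\cD$ by a modification, then
$\langle\cD'\rangle\equiv\langle\cD\rangle$.
\item{iii.} If the geometric generic fiber of $\cA$ is unstable or nonreduced,
then $\langle\cD\rangle\equiv0$.
\end{description}
\end{lem}

\pf (i) The algebras $\cA$ and $\cB$ define the same scheme $V_X$, whose normal
cone lies in $E_\cB\subset E_\cA$. Hence
$\iota^!_\cA=c_{\rm top}(E_Q)\cap\iota^!_\cB$, where $E_Q=\pi_*(Q\otimes\cN)$.
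The rank $c_1(\cN)\cdot[Q]$ of $E_Q$ takes only finitely many values, for all
$X$ in our list. By interpolation in $\ch_0$, we can therefore write
$c_{\rm top}(E_Q)$ as one fixed polynomial in $\ch_0(E_Q),\ch_1(E_Q),\dots$.

Let $\pi:\Sigma\to V$ and $f:\Sigma\to\bP$ be the family of maps defined by
$\cB$, so that $Q$ is a $V$-flat sheaf on $\Sigma$. By the bivariant
Riemann-Roch theorem \cite[Example~18.3.16]{fulton}, there is a bivariant class
$\theta$ for $\pi$, depending only on $Q$, such that
\[
\ch(E_Q)\cap\xi=\pi_*\big(f^*\ch(\cN)\cap\theta(\xi)\big),\qquad \xi\in A_*(V_X).
\]
Use this once for each factor of a monomial in the $\ch_j(E_Q)$, and commute
$\theta$ with $\iota^!_\cB$. We obtain a combination of data whose bases are
subvarieties of fiber powers of $\Sigma\to V$. They have one new map $p_i$ for
each factor, and their algebra is the pullback of $\cB$, which has smaller
degree.

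(ii) Let $Y\subset V$ be the divisor of Lemma~\ref{modify}, and let
$\widetilde V$ be the blowup of $V\times\bA^1$ along $Y\times0$. Pull back $\cA$,
and take the kernel of its map to $Q$ along the proper transform of
$Y\times\bA^1$. This is a family of genus zero algebras on $\widetilde V$, equal
to $\cA'$ over $1\in\bA^1$.

The fiber over $0$ is the union of $V$ and a $\bP^1$-bundle over $Y$. The proper
transform of $Y\times\bA^1$ misses $V$, so the family there is $\cA$. It meets
the $\bP^1$-bundle in a section $\infty$, so the family there contains the
pullback of $\cB$, with quotient $Q(-\infty)$. The maps $z$ and $p_i$ are pulled
back from $V$, so the fibers over 0 and 1 give the same class. Now apply (i) to
the components of the $\bP^1$-bundle.

(iii) If the generic fiber is unstable, blow up and modify until $Y=V$. Then
$Q\ne0$, and we conclude by (i) and (ii).

Suppose that the geometric generic fiber $\cA_K$ is nonreduced. Its nilradical
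is acyclic, since the reduced curve is connected. Let $Q$ be a minimal nonzero
acyclic nilpotent ideal. We claim that $Q^2=0$. The kernel of an
$\cA_K$-linear endomorphism of $Q$ is acyclic, so all such endomorphisms are
scalars. If $I$ is the annihilator of $Q$, it follows that $h^0(\cA_K/I)=1$, and
so $I$ is acyclic. The ideal $Q+I$ is proper, hence has no sections, and
therefore $Q\cap I$ is acyclic. It contains the last nonzero power of $Q$. By
minimality $Q\subset I$, as claimed.

After an alteration, $Q$ extends to a subsheaf of $\cA$ with flat quotient
$\cB$, by properness of the Quot scheme. It is still an ideal of square zero.
Its fibers have $\chi=0$ and no sections, so $\cB$ is a family of genus zero
algebras. The algebra $\cA[s]+s^{-1}Q[s]$ over $V\times\bA^1$ degenerates $\cA$
to $\cB\oplus Q$ without changing the class of the datum. Now (i) applies. \qed

Call a datum {\em nodal\/} if its generic algebra is stable, and if $\cA$ and
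the $p_i$ are the pullbacks of $f_*\cO$ and the evaluation maps under a morphism
$V\to\Mbar_{0,m}(\bP,e)$.

\begin{lem}\label{shape}
The class $\sum_{\deg\b=d}(\GW_\b-\GV_\b)$ is a linear combination of classes of
nodal data of degree less than $d$.
\end{lem}

\pf The proof of Proposition~\ref{space} passes from an alteration of
$\Mbar_{0,0}(\bP,d)$ to an alteration of $R(\bP,d)$ of the same degree, by
blowups and modifications. By Lemma~\ref{lower}(ii), our class is a combination
of classes of data of degree less than $d$. By induction on the degree, it
suffices to show that each $\langle\cD\rangle$ is congruent to a multiple of the
class of a nodal datum of the same degree, or to zero.

By Lemma~\ref{lower}(iii) we may assume that the generic algebra is stable and
reduced. A reduced genus zero curve is a tree of smooth rational curves meeting
like coordinate axes. Inserting a contracted $\bP^1$ at each point with at least
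three branches gives a stable map with the same algebra. We can add marked
points lying over the $p_i$, stabilizing if necessary. After an alteration this
map extends over $V$ and gives a nodal datum $\cD'$.

Modify the algebras of $\cD$ and $\cD'$ until all fibers are stable. On a common
blowup the two families are generically isomorphic. They are then isomorphic, by
the separatedness of $S(\bP,e)$ and Lemma~\ref{algebra}. So
$\langle\cD\rangle\equiv\langle\cD'\rangle$ by Lemma~\ref{lower}(ii). \qed

\subsection{Computation of the coefficients.}

The proof of the next lemma follows the argument in \cite[Section~3.2]{katz}. It
applies equally to a smooth formal neighborhood of $C$.

\begin{lem}\label{negative}
Let $C\simeq\bP^1$ be a curve with globally generated conormal bundle in a
smooth variety. The only stable sheaf of dimension 1 with $\chi=1$ supported on
$C$ is $\cO_C$.
\end{lem}

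\pf A nonzero section of such a sheaf $F$ generates a subsheaf $\cO_\Gamma$ with
$C\subset\Gamma$. The graded pieces of its $I_C$-adic filtration are globally
generated, so each nonzero piece has $\chi\ge1$. The first piece is $\cO_C$.
Stability now forces $F=\cO_\Gamma=\cO_C$. \qed

\noindent{\em Proof of Theorem~\ref{covers}.\/}
Let $\cD$ be a nodal datum of degree $e<d$, and let $\tau$ be the dual tree of
its generic stable map, with the markings forgotten. Each noncontracted
component $\Sigma_u$ is birational to its image. Otherwise, if $\nu$ is the
normalization of the image, $f_*\cO_{\Sigma_u}/\nu_*\cO_{\bP^1}$ would be a
nonzero acyclic quotient of a stable sheaf with $\chi=1$. Hence
\[
z=\sum_uw_uf_*[\Sigma_u]
\]
with integers $w_u\ge1$, and $w_u>1$ for some noncontracted component. This
formula extends $z$ to all of $\Mbar_\tau(\bP)$.

After an alteration, $V$ maps to $\Mbar_{\tau'}(\bP)$, where $\tau'$ is $\tau$
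with $m$ legs attached. That stack is smooth, so the image of $[V]$ is dual to a
Chow cohomology class $a$. The forgetful map
$\varphi:\Mbar_{\tau'}(\bP)\to\Mbar_\tau(\bP)$ is flat and proper. Therefore
\[
\langle\cD\rangle=z_*\,b\big([\Mbar_\tau(X)]^\vir\big),\qquad
b(\xi)=\varphi_*\Big(a\prod_i\mathrm{ev}_i^*\ch_{l_i}(\cN)\cap\varphi^*\xi\Big).
\]
The operator $b$ is homogeneous and preserves supports. So if it is nonzero, it
lowers dimension by some $j\ge0$.

Consider the part of $\Mbar_\tau(X)$ where the vertices have classes $\b_u$. It
maps to $Z_\b$ with $\b=\sum w_u\b_u$. By the axioms for cutting edges and
forgetting tails \cite{behrend}, its virtual class vanishes if $v(\b_u)<0$ for
some $\b_u\ne0$. By semipositivity we may thus assume that
$c_1(X)\cdot\b_u\ge0$ for all $u$. The contribution to $\langle\cD\rangle$ then
has dimension
\[
v(\b)-\sum_u(w_u-1)\,c_1(X)\cdot\b_u-\#\{\mbox{edges of }\tau\}-j .
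\]
This equals $v(\b)$ only if $\tau$ has one vertex, $j=0$ and $c_1(X)\cdot\b=0$.
Taking the part of Lemma~\ref{shape} in dimension $v(\b)$ proves the theorem
when $c_1(X)\cdot\b\ne0$.

In the remaining case $z=[k]\circ c$ with $k=d/e$. The operator $b$ multiplies
by the degree of $a\prod\mathrm{ev}_i^*\ch_{l_i}(\cN)$ on a fiber
$\varphi^{-1}[f]$. This number depends only on the map $f$ to $\bP$ and the
bundle $f^*\cN$ on its source, and is unchanged when they are deformed. Both
deformation problems are unobstructed, so we can make the source smooth. As
$c_1(X)\cdot\b=0$, the bundle then has the Chern character of
$f^*T_\bP-\cO^n$. So the number is independent of $f$ and $X$. We have shown
that there are constants $\lambda_k$, the same for all members of our list, with
\begin{equation}\label{universal}
\GW_\b-\GV_\b=\sum_{k\mid\b,\ k>1}\lambda_k\,[k]_*\GW_{\b/k}
\end{equation}
whenever $\deg\b=d$ and $c_1(X)\cdot\b=0$.

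Apply this to $X_e$, where $d=eh$ and $h>1$. Here $Z_\b$ is a copy of
$\bA^{n-3}$, and $\GV_\b=0$ by Lemma~\ref{negative}. By the Aspinwall-Morrison
formula \cite{manin}, covers of degree $i$ contribute $i^{-3}$ times the
fundamental class. So (\ref{universal}) reads
\[
\sum_{k\mid h,\ k>1}k^3\lambda_k=1\qquad(h\mid d,\ h>1).
\]
Hence $\lambda_k=-\mu(k)/k^3$, where $\mu$ is the M\"obius function. Thus
$\GV_\b=\sum_{k\mid\b}\mu(k)k^{-3}[k]_*\GW_{\b/k}$ on our original variety.
Since $d$ was arbitrary, M\"obius inversion gives (\ref{main}). \qed

\section{Calabi-Yau threefolds.}\label{sec:cy}

Now let $X$ be a threefold with volume form $\omega$, and write $S=S(X,\b)$ and
$R=R(X,\b)$. To prove Theorem~\ref{dt} we deform the neighborhoods of all the
cycles at once, so generically that the two virtual classes can be compared over
smooth curves.

We use Grothendieck's finiteness, comparison and existence theorems \cite{ega},
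and intersection theory over a regular base \cite[Section~20.1]{fulton}. We also
use Serre duality for properly supported sheaves on smooth formal schemes
\cite{ajl,ns}; its trace $\int$ is given by residues and commutes with base
change. Differential forms and the tangent sheaf $T$ are relative to the base.

\subsection{A generic deformation.}

Let $P$ be the projective space of Chow forms of degree $d$, with the forms of
the cycles in $\overline X$ that meet $\overline X-X$ removed. Then $Z=c(S)$ is
closed in $P$. By Jouanolou's device, choose a torsor $B\to P$ under a vector
bundle, with $B$ affine. Let $\widetilde Z\subset B$ be the preimage of $Z$, and
write $z_b$ for the cycle given by $b\in\widetilde Z$. Put
\[
\widetilde S=\{(F,b)\mid [F]=z_b\}\subset S\times B,\qquad
\Gamma=\{(x,b)\mid x\in z_b\}\subset X\times B,
\]
with reduced structures. Let $\cI$ be the ideal of $\Gamma$, and let $\fX_0$ be
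the completion of $X\times B$ along $\Gamma$. Since $\Gamma\to B$ is projective
with fibers of dimension at most 1, coherent sheaves on thickenings of $\Gamma$
have no $H^2$. Fix $q$ so that
\begin{equation}\label{thick}
\cI^q\,\cO_{X\times b}\subset(\mathrm{Fitt}\,F\cdot\mathrm{Fitt}\,F')^3
\qquad\mbox{for all }(F,b),(F',b)\in\widetilde S .
\end{equation}

A general hypersurface $D$ of large degree contains no component of any $z_b$.
Then $\Gamma-D$ and $\Gamma\cap D$ are affine. If hats denote completion along
$D$, there is an exact sequence of flat sheaves on $\fX_0$
\begin{equation}\label{gluing}
0\to\cO\to\cO(*D)\oplus\widehat\cO\to\widehat\cO(*D)\to0 .
\end{equation}
After tensoring with $\Omega^1/\cI^q\Omega^1$, the middle term has no $H^1$. So
we can choose sections $\alpha_1,\dots,\alpha_r$ of $\widehat\Omega^1(*D)$ whose
coboundaries generate the finite $\cO(B)$-module $H^1(\Omega^1/\cI^q\Omega^1)$.
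Let $v_i$ be the vector field whose contraction with $\omega$ is $d\alpha_i$.
Then
\[
\phi=\exp(t_1v_1)\cdots\exp(t_rv_r)
\]
is an automorphism of $\widehat\cO(*D)[[t]]$ preserving $\omega$. Define
\[
\cO_\fX=\{(g,h)\in\cO(*D)[[t]]\oplus\widehat\cO[[t]]\mid\phi(g)=h\}.
\]
This is the kernel of a map which reduces modulo $t$ to the surjection in
(\ref{gluing}), so it is a flat deformation of $\cO_{\fX_0}$. We obtain a formal
scheme $\fX$, smooth over the completion $\Lambda$ of $\cO(B)[t]$ along
$\widetilde Z\times0$, with a volume form. Put $\rho=\dim B+r$.

The vector field $\phi^{-1}\partial\phi/\partial t_i$ is the transform of $v_i$
by an automorphism which preserves $\omega$ and is the identity modulo $t$. Let
$a_i\in H^1(\fX,\Omega^1)$ be the coboundary of the same transform of
$\alpha_i$. Up to sign, the Kodaira-Spencer class of $\partial/\partial t_i$ is
then
\begin{equation}\label{ks}
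da_i\in H^1(\Omega^2)=H^1(T).
\end{equation}

Let $\fS$ be the functor of families of stable sheaves with $\chi=1$ on
$\fX/\Lambda$ whose closed points belong to $\widetilde S$. Modulo $t$ it is the
completion of $S\times B$ along $\widetilde S$. In place of Chow coordinates we
use the {\em periods\/} $\int a_i\cup\ch_2(F)$, where
$\ch_2(F)\in H^2_{\mathrm{supp}F}(\Omega^2)$ is defined by the Atiyah class.
They are functions on $\fS$. For a sheaf over a field, whose components have
multiplicities $m_j$ and normalizations $\Sigma_j$, they equal
\begin{equation}\label{period}
\sum_jm_j\int_{\Sigma_j}a_i .
\end{equation}

Let $O$ be a complete Noetherian local $\bC$-algebra with residue field $\bC$,
and let $F,F'\in\fS(\spf O)$ lie over the same point of $\spf\Lambda$. Let
$\mathfrak a$ be the product of their Fitting ideals. The subschemes defined by
the powers of $\mathfrak a$ are proper formal curves over $O$, so they
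algebraize. We may therefore restrict everything to a geometric point $\spec K$
of $\spec O$.

\begin{lem}\label{separate}
Let $I$ be the ideal of the reduced union of the supports of $F_K$ and $F'_K$.
The $a_i$ span $H^1(\Omega^1/I^3\Omega^1)$. If $F_K$ and $F'_K$ have the same
periods, they have the same cycle.
\end{lem}

\pf On these curves $H^1$ is right exact and commutes with base change. By
(\ref{thick}) and Nakayama's lemma, the $a_i$ generate the $O$-module
$H^1(\Omega^1/\mathfrak a^3\Omega^1)$. This gives the first assertion. It
follows that they span $\bigoplus_jH^1(\Sigma_j,\Omega^1)=\bigoplus_jK$, so the
numbers (\ref{period}) determine the $m_j$. \qed

The periods define a map $\fS\to\spec\cO(B)[t_1,\dots,t_r,y_1,\dots,y_r]$. Let
$A$ be the completion of this ring along the image of $\widetilde S$, which is
closed, and let $J\subset A$ be the ideal of that image. The ring $A$ is
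regular, and its maximal ideals all have height $\rho+r$.

\begin{lem}\label{algebraize}
There is a projective scheme $C\to\spec A$ with fibers of dimension at most 1,
whose $J$-adic completion is a closed subscheme of $\fX_A$, with the following
property. Let $\bS$ be the moduli scheme of stable sheaves on $C/A$ of degree
$d$ with $\chi=1$ and periods $y_i$. Then $\fS$ is the $J$-adic completion of
$\bS$.
\end{lem}

\pf Put $\fS_k=\fS\times_AA/J^k$. Then $\fS_1$ is a closed formal subscheme of
the completion of $S\times B$. We claim that the ideal of $\widetilde S$ is
nilpotent on it. If not, some arc $\spf\bC[[\epsilon]]\to\fS_1$ does not lie in
$\widetilde S$. After a ramified cover, its image in $\spec A/J$ lifts to
$\widetilde S$. The two arcs have the same image in $B$ and the same periods. By
Lemma~\ref{separate} they have the same generic cycle, so the first arc does lie
in $\widetilde S$. This proves the claim.

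Thus the universal sheaf over $\fS_1$ is killed by an ideal of definition of
$\fX$, and the one over $\fS_k$ is killed by its $k$th power. Thickenings of
$\Gamma$ in $\fX$ are projective, since the polarization extends by the
vanishing of $H^2$. So $\fS_k$ is cut out by the period equations in Simpson's
moduli space for such a thickening. Hence $\fS$ is a proper $J$-adic formal
scheme over $A$, and so is the support $\mathfrak W$ of its universal sheaf.

Let $\mathfrak C\subset\fX_A$ be the scheme-theoretic image of $\mathfrak W$. On
an affine open set of $\fX_A$, choose finitely many functions $u$ generating its
ring modulo an ideal of definition. The preimage of this set in $\mathfrak W$ is
proper over the $J$-adic completion of $A[u]$. By the finiteness theorem its
ring of functions is finite over that completion, and so is the subring of
functions on $\mathfrak C$. Thus $\mathfrak C$ is $J$-adic. It is proper and has
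an ample line bundle, so it algebraizes to a projective scheme $C$. The period
equations cut out $\fS_k$ in the moduli space of $C\otimes A/J^k$, as required.
\qed

The infinitesimal neighborhoods of $\mathfrak C$ in $\fX_A$ algebraize in the
same way. Their union is a formal neighborhood $\cX$ of $C$ over the ordinary
scheme $\spec A$. It is smooth of relative dimension 3, as one sees on the
completed local rings at closed points of $C$. It inherits the volume form, the
classes $a_i$ and formula (\ref{ks}). Lemma~\ref{separate} applies at every
geometric point of $\bS\times_A\bS$, since each lifts to the completed local
ring of a closed point.

\begin{lem}\label{dimension}
The image $\bY$ of $\bS$ in $\spec A$ has dimension at most $\rho$. Over the
geometric generic point of a component of dimension $\rho$, the sheaves are
supported on a single smooth connected curve. If that curve is rational, its
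normal bundle is $\cO(-1)^2$.
\end{lem}

\pf Let $\mathfrak p\in\bY$, and let $K$ be the algebraic closure of its residue
field. Let $\Theta$ be the space of $K$-linear combinations of vector fields on
$B\times\bA^{2r}$ which kill $\mathfrak p$, viewed as derivations $A\to K$.
Since $A_{\mathfrak p}$ is regular, $\dim\Theta\ge\dim A/\mathfrak p$.

By Lemma~\ref{separate} the sheaves over $K$ have a common support, which is
connected by stability. Choose a finite birational map $f$ onto it from a
connected reduced curve $\Sigma$ with $\delta$ nodes, $\kappa$ ordinary cusps,
and no other singularities. If the support is singular, we can arrange that
$\delta+\kappa>0$: glue points of the normalization which have the same image,
or pinch a point where its differential vanishes.

Since $\fX_A$ is pulled back from $\Lambda$, the absolute tangent sheaf of $\fX$
gives an extension $0\to T\to\cT\to T_\Lambda\otimes\cO\to0$ on $\cX$. Put
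$N_f=f^*T/T_\Sigma$ and $\mathrm{Def}=H^0(f^*\cT/T_\Sigma)$. The latter is the
space of first order deformations of $f$, locally trivial on $\Sigma$, in which
the point of $\Lambda$ may move. There is an exact sequence
\[
0\to H^0(N_f)\to\mathrm{Def}\to T_\Lambda\otimes K\to H^1(N_f).
\]
Its last map is surjective by (\ref{ks}) and Lemma~\ref{separate}, because
$d:\Omega^1/I^2\Omega^1\to T/IT$ is surjective at smooth points of the support.
Now $\chi(f^*T)=3\chi(\cO_\Sigma)$. The sheaf $T_\Sigma$ consists of the vector
fields on the normalization which vanish above the singular points, so
$\chi(T_\Sigma)=3\chi(\cO_\Sigma)+\delta+2\kappa$. Hence
\[
\dim\mathrm{Def}=\rho-\delta-2\kappa .
\]

Any $\partial\in\Theta$ extends uniquely to $K$. Base change along
$1+\epsilon\partial:K\to K[\epsilon]/\epsilon^2$ deforms $f$, and the
deformation of $\Sigma$ is locally trivial since its singularities are defined
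over $\bC$. This gives a linear map $\Theta\to\mathrm{Def}$. If $\partial$ is in
the kernel, then it kills $\Lambda$ and does not move $f$. As the $a_i$ are
defined over $\Lambda$, (\ref{period}) gives $\partial y_i=0$, so $\partial=0$.
Therefore $\dim A/\mathfrak p\le\rho-\delta-2\kappa$. This proves the first two
assertions, and shows that $\Theta=\mathrm{Def}$ when
$\dim A/\mathfrak p=\rho$.

Suppose in addition that $\Sigma\simeq\bP^1$. The pair $(\Sigma,N_f)$ is defined
over $\bC$, so every element of $\Theta=\mathrm{Def}$ deforms it trivially. On
the other hand, $d$ takes $I^2\Omega^1$ to vector fields vanishing on $\Sigma$.
Their normal derivatives give all traceless endomorphisms of $N_f$: use the
forms $g\,dx$, where $x$ is a coordinate on $\Sigma$ and $g$ is quadratic in the
normal directions. By Lemma~\ref{separate}, each class in
$H^1(\mathcal{E}nd_0N_f)$ thus comes from a combination of the $a_i$. In the
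corresponding direction of $\Lambda$ the curve $\Sigma$ persists, and $N_f$
deforms by the given class. So $H^1(\mathcal{E}nd_0N_f)=0$. Since $N_f$ has
degree $-2$, it is $\cO(-1)^2$. \qed

\subsection{Comparison of the virtual classes.}

Embed $C$ in $\bP'\times\spec A$ for a projective space $\bP'$, so that $\bS$ is
closed in $S(\bP',d')\times\spec A$ for some $d'$. Let $\bR\subset\bS$ be the
preimage of $R(\bP',d')$. By Proposition~\ref{space}, its completion
parametrizes the finite maps to $\fX$ from curves in $\fR$ whose algebra lies in
$\fS$.

Let $\bM$ be either $\bS$ or $\bR$. It is defined by an ideal $\mathcal K$ in a
scheme $W=W_0\times\spec A$. For $\bS$ we take $W_0$ to be a projective space
containing $S(\bP',d')$, with cotangent bundle $\Omega_0$. For $\bR$ we take
$W_0=R(\bP',d')$, with relative cotangent bundle $\Omega_0$ over $\fR$. The
completion of
\[
\mathbf L=\Big[\mathcal K/\mathcal K^2\to\Omega_0|_\bM\oplus\bigoplus_i\cO_\bM\,dy_i\Big]
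\]
is the truncated cotangent complex of the formal moduli space, relative to
$\Lambda$ or to $\fR\times\spf\Lambda$. Let $\mathbf E$ be the complex
\[
\big(\tau^{[1,2]}R\pi_*R\mathcal{H}om(F,F)\big)^\vee[-1]
\qquad\mbox{or}\qquad(R\pi_*f^*T)^\vee,
\]
formed on $\cX$. It is perfect of amplitude $[-1,0]$. In the first case this is
because $\Hom(F,F)$ and its Serre dual $\ext^3(F,F)$ are trivial line bundles.

The Atiyah class of $F$ \cite{ht}, or the differential of $f$ \cite{bf}, gives
the usual obstruction theory on the formal moduli space. By the comparison
theorem it is the completion of a morphism $\mathbf E\to\mathbf L$. This
morphism is bijective on $h^0$ and surjective on $h^{-1}$, since both properties
can be checked after completion. Choose a locally free resolution
$\mathbf E^\vee=[E_0\to E_1]$. As in \cite{bf}, the normal cone $C_{\bM/W}$
determines a cone in $E_1$, whose intersection with the zero section is a class
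$[\bM]^\vir\in A_\rho(\bM)$.

\begin{prop}\label{generic}
The classes $[\bS]^\vir$ and $[\bR]^\vir$ have the same image in $A_\rho(\bY)$.
\end{prop}

\pf By Lemma~\ref{dimension} this group is free on the components of dimension
$\rho$. Let $\eta$ be the generic point of one of them, and let $\Sigma$ be the
corresponding smooth curve. We compare the two coefficients.

If $\Sigma$ is rational, then by Lemma~\ref{negative} each of $\bS$ and $\bR$
has the single geometric point $\cO_\Sigma$ over $\eta$. The obstruction spaces
$\ext^2(\cO_\Sigma,\cO_\Sigma)$ and $H^1(T|_\Sigma)$ vanish. So both schemes are
regular there, their virtual classes are their fundamental classes, and both
coefficients are 1.

If $\Sigma$ has positive genus, then $\bR$ is empty over $\eta$. We show that
the coefficient of $[\bS]^\vir$ vanishes, using the cosection argument of Kiem
and Li \cite{kl}. By right exactness of $H^1$, there is a class
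$\gamma\in H^1(C,\cO_C)$ with $\gamma|_\Sigma\ne0$. Multiplication by $\gamma$
defines a map on $\bS$
\[
\sigma:\ext^2(F,F)\to\ext^3(F,F)=\cO_\bS .
\]
For $F$ over $\eta$, the class $\gamma\cdot\mathrm{id}$ in
$H^1(\mathcal{E}nd\,F)\subset\ext^1(F,F)$ is nonzero. Indeed, its trace on the
vector bundle $(F|_\Sigma)/\mbox{torsion}$ is a positive multiple of
$\gamma|_\Sigma$. By Serre duality $\sigma$ is surjective over a neighborhood of
$\eta$.

Next we show that $\sigma$ vanishes on the reduced cone. Locally, $\bS$ and its
obstruction theory are given by a section $s$ of a vector bundle on $W$. We have
$\sigma(\partial s)=0$ on $\bS$ for every vector field $\partial$ on
$W_0\times B\times\bA^{2r}$. For vector fields relative to $\Lambda$ this holds
by the definition of the obstruction sheaf. In general, the class of
$\partial s$ is the product of a Kodaira-Spencer class with the Atiyah class,
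and the product of the former with $\gamma$ lies in $H^2(T|_C)=0$.

Each component of the projectivized normal cone is dominated by a prime divisor
of the normalized blowup of $W$ along $\bS$. At its generic point, with
uniformizer $\epsilon$, write $s=\epsilon^ms_0$, where $m\ge1$ and $s_0$ does
not vanish. By the Jacobian criterion \cite[Section~30]{matsumura}, the local
ring there has a derivation $\partial$ with $\partial\epsilon=1$ which acts on
$\cO_W$ as a combination of the vector fields above. Hence
\[
m\epsilon^{m-1}\sigma(s_0)\equiv\sigma(\partial s)\equiv0\pmod{\epsilon^m},
\]
and $\sigma(s_0)$ vanishes on the divisor. Over a neighborhood of $\eta$, the
cone is therefore supported in a subbundle of $E_1$ with quotient $\cO$. Its
intersection with the zero section is 0. \qed

\noindent{\em Proof of Theorem~\ref{dt}.\/}
We restrict Proposition~\ref{generic}, first to $t=0$ and then to the graph
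$\Delta:B\to P\times B$. A prime will denote restriction to $t=0$, and $M$ will
denote $S$ or $R$.

The Gysin pullback of $[C_{\bM/W}]$ to $t=0$ is rationally equivalent to
$[C_{\bM'/W'}]$, as in \cite[Proposition~7.2]{bf}. So $[\bM]^\vir$ pulls back to
$[\bM']^\vir$, and the two classes $[\bM']^\vir$ have the same image in
$A_*(\bY')$.

The completion of $\bM'$ is the completion of $M\times B$ along
$\widetilde M=\widetilde S\cap(M\times B)$, with its usual obstruction theory.
Algebraizing the universal family on $\overline X$ gives a morphism
$\bM'\to M\times B$. It is an isomorphism on completed local rings at closed
points, hence flat. Normal cones commute with flat pullback, so $[\bM']^\vir$ is
the pullback of $[M]^\vir\times[B]$. The preimage of $\widetilde M$ in $\bM'$
has completion $\widetilde M$, and so equals $\widetilde M$. Consequently
\begin{equation}\label{graph}
\Delta^![\bM']^\vir=\Delta^!\big([M]^\vir\times[B]\big)\in A_*(\widetilde M),
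\end{equation}
and this is the flat pullback of $[M]^\vir$ along $B\to P$.

Let $\bY''$ be the image of $\bS'$ in $\bY'\times P$. By Lemma~\ref{separate},
the proper map $\bY''\to\bY'$ is bijective on geometric points, so it induces an
isomorphism of Chow groups. Thus the two classes $[\bM']^\vir$ have the same
image in $A_*(\bY'')$. Apply $\Delta^!$. The fiber product
$\bY''\times_{P\times B}B$ is the image of $\widetilde S$, so it is proper over
$\widetilde Z$. By (\ref{graph}), $c_*[S]^\vir$ and $c_*[R]^\vir$ have the same
pullback to $\widetilde Z$. Pullback along a torsor under a vector bundle is an
isomorphism of Chow groups, so they agree in $A_0(Z)$. \qed

\noindent
{\em Question:\/} For a Calabi-Yau threefold, do $[S(X,\b)]^\vir$ and
$[R(X,\b)]^\vir$ already agree in $A_0(S(X,\b))$?

\section*{Appendix: A variety which is not semipositive.}

Let $X$ be the total space of $\cO(-1)^4$ over $\bP^2$, and let $\b$ be the
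class of a conic. Then $c_1(X)\cdot\b=-2$, $v(\b)=1$ and $Z_\b=\bP^5$. On
$\Mbar_{0,0}(\bP^2,2)$, let $H$ and $L$ be the divisors of conics through a
point and tangent to a line. If $h$ is the pullback of the hyperplane class to
the universal curve, then $L=\pi_*(h^2+h\,c_1(\omega_\pi))$. By
Grothendieck-Riemann-Roch, the line bundle $R^1\pi_*f^*\cO(-1)$ has first Chern
class $-L/2$. Two conics pass through a point and touch four lines, so
$\GW_\b\in A_1(\bP^5)_\bQ$ has degree
\[
H\cdot(L/2)^4=\frac2{16}=\frac18 .
\]
The degree of $\GV_\b$ is an integer. Hence (\ref{main}) fails for this $X$.

\end{document}
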